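\documentclass{amsart}

\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{claim}{Claim}

\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Fin}{\mathrm{Fin}}
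\newcommand{\res}{{\upharpoonright}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Agr}{Agr}

\begin{document}

\title[On a question of Farah]{On a question of Farah: a lifting theorem for all Borel ideals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A lifting of a homomorphism $\Phi:\mathcal{P}(\omega)\to\mathcal{P}(\omega)/\mathcal{I}$ is a map which picks a representative of each value of $\Phi$. Answering a question of I. Farah for Borel ideals, we show that under the Proper Forcing Axiom every such homomorphism has a continuous lifting on a nonmeager ideal, whatever the Borel class and the Borel separation rank of $\mathcal{I}$. Consequently, under this axiom, if one Borel quotient of $\mathcal{P}(\omega)$ embeds into another, then some embedding has a continuous lifting.
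\end{abstract}

\maketitle

\section{Introduction}

By an \emph{ideal} we mean a family of subsets of $\omega$ which is hereditary, closed under finite unions and includes $\Fin=[\omega]^{<\omega}$. Ideals by which we divide are proper, but the others may equal $\cP(\omega)$. Topological notions refer to the Cantor topology of $\cP(\omega)$. A set is \emph{everywhere nonmeager} in a space if it is nonmeager in each nonempty open subset of that space.

A map $\Phi:\cP(\omega)\to\cP(\omega)/\I$ is a \emph{homomorphism} if it preserves $\cap$ and $\sd$ (it need not preserve the unit). A function $F:\cP(\omega)\to\cP(\omega)$ is a \emph{lifting of $\Phi$ on} $\K\subseteq\cP(\omega)$ if $F(x)\in\Phi(x)$ for all $x\in\K$. For $\K=\cP(\omega)$ we just call $F$ a \emph{lifting}. The two-valued homomorphism given by a free ultrafilter has no continuous lifting, so in general one asks for a continuous lifting on a nonmeager ideal.

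S. Shelah \cite{Shelah} proved that consistently all automorphisms of $\cP(\omega)/\Fin$ are trivial. This was derived from the Proper Forcing Axiom (PFA) by S. Shelah and J. Stepr\={a}ns \cite{SS}, and from the Open Coloring Axiom together with Martin's Axiom by B. Veli\v{c}kovi\'{c} \cite{Vel}. I. Farah showed that forcing axioms give a continuous lifting on a nonmeager ideal for every homomorphism into $\cP(\omega)/\I$, first when $\I$ is an analytic P-ideal \cite{AQ}, and then when $\I$ is countably $d$-determined by closed approximations, for a suitable $d$ (\cite[Theorem 10.4]{Luzin}, \cite[Theorem 1.4]{Biba}). All these ideals are $F_{\sigma\delta}$. Our subject is the following problem.

\begin{question}[{\cite[Introduction]{Biba}, see also \cite[\S 7.2]{Corona}}]
\label{question}
Do forcing axioms give the same conclusion for ideals $\I$ which are not countably determined by closed approximations, or even not $F_{\sigma\delta}$?
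\end{question}

The difficulty can be described in terms of the \emph{Borel separation rank} of G. Debs and J. Saint Raymond \cite{Debs}. This is the least $\alpha$, denoted $\rk(\I)$, for which some $\mathbf{\Sigma}^0_{1+\alpha}$ set includes $\I$ and misses the dual filter. Every $F_{\sigma\delta}$ ideal has rank $1$ (cf. \cite[Theorem 9.1]{Debs}), and the proofs just quoted turn $F_\sigma$ approximations of $\I$ into open colorings. In higher ranks no $F_\sigma$ set separates the ideal from its dual filter. Nor can one rely on the Fubini powers of $\Fin$ as test objects: A. Kwela \cite{Kwela} found a Borel ideal of rank $>2$ containing no copy of $\Fin^3$.

We answer Question \ref{question} positively for all Borel ideals. In Theorem \ref{main} we prove that \emph{under PFA, for every Borel ideal $\I$, every homomorphism $\Phi:\cP(\omega)\to\cP(\omega)/\I$ has a continuous lifting on a nonmeager ideal}. It follows that under PFA embeddability between Borel quotients is always witnessed continuously (Corollary \ref{cor}), whereas under the Continuum Hypothesis any two of these algebras embed into each other. Our argument does not cover analytic ideals which are not Borel.

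The closest earlier result on arbitrary Borel ideals is due to I. Farah and S. Shelah \cite{FS}. They built a particular forcing extension in which isomorphisms between Borel quotients have continuous liftings and homomorphisms have them locally. The statement that PFA suffices for isomorphisms, listed there as the conjecture (RC1), is a special case of Corollary \ref{cor}.

The proof uses no structure theory of $\I$. The Open Coloring Axiom is replaced by a dichotomy for Borel relations of any complexity (Proposition \ref{dichotomy}). In Section 2 we define frozen sequences, which satisfy a condition like that of a Luzin gap at every node of a Borel code. Sections 3 and 4 prove the dichotomy and Section 5 applies it twice.

Several ingredients are borrowed. We force with models as side conditions, following S. Todor\v{c}evi\'{c} \cite{Tod}, and make the chain of models continuous by decorations, as I. Neeman does in \cite{Neeman}. Lemma \ref{nodes} is a form of the preservation of predense sets from \cite{Shelah} and \cite{SS}. The treatment of open sets of models was influenced by \cite{Moore} and by the stationary tower. The plan of Section 5 (local liftings along perfect almost disjoint families, then gluing with the help of Martin's Axiom) follows \cite{Vel}, \cite{DFV} and \cite{Biba}.

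We will use the Jalali-Naini--Talagrand theorem (see \cite[Theorem 3.10.1]{AQ}): an ideal is meager if and only if $\omega$ has a partition into finite intervals such that no union of infinitely many of them is in the ideal, and this is the case for every proper ideal with the Baire property. From \cite{Kechris} we need the Kuratowski--Ulam theorem (8.41), the preservation of Borel sets by category quantifiers (16.1) and the Jankov--von Neumann theorem (18.1), by which analytic sets have Baire measurable uniformizations. We also freely press down on, project and lift stationary families of countable sets.

\section{Frozen sequences}

Put $\X=\cP(\omega)\times\cP(\omega)$. We code Borel subsets of $\X^2$ using a single connective.

\begin{definition}
Each clopen set $\varphi\subseteq\X^2$ is a \emph{formula} of height $\hgt(\varphi)=0$. In this case $\|\varphi\|=\varphi$, and $\varphi_n$ denotes $\X^2\setminus\varphi$ for every $n$. Each sequence $\varphi=(\varphi_n)_{n\in\omega}$ of formulas is a formula, with:
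$$\hgt(\varphi)=\big(\sup_n\hgt(\varphi_n)\big)+1,\qquad\|\varphi\|=\X^2\setminus\bigcup_n\|\varphi_n\|.$$
A \emph{fragment} is a countable set of formulas which contains all clopen sets and is closed under the maps $\varphi\mapsto\varphi_n$.
\end{definition}

Every Borel subset of $\X^2$ is of the form $\|\varphi\|$. Until the end of Section 4 we fix a fragment $\cL$ and a formula $\psi\in\cL$.

\begin{lemma}
\label{truth}
Let $T\subseteq\cL$ and let $(\xi_k)$ be a sequence in $\X^2$. Suppose that each $\varphi\in\cL$ belongs to $T$ if and only if no $\varphi_n$ does, and that each clopen $\varphi\in T$ contains almost all $\xi_k$. Then $(\xi_k)$ converges to some $\xi$ and $T=\{\varphi\in\cL:\ \xi\in\|\varphi\|\}$.
\end{lemma}

\begin{proof}
Exactly one of any two complementary clopen sets is in $T$. This gives convergence, and the conclusion for clopen $\varphi$. The rest is an induction on the height.
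\end{proof}

\begin{definition}
\label{frozen}
A sequence $(z_\alpha,z'_\alpha)_{\alpha<\omega_1}$ in $\X^2$ is \emph{frozen} if there are relations $L_\varphi\subseteq\{(\alpha,\beta):\alpha\leq\beta<\omega_1\}$, for $\varphi\in\cL$, and sets $W_{\gamma,n}\subseteq\omega_1$, for $\gamma<\omega_1$ and $n\in\omega$, such that:
\begin{itemize}
\item[(F1)] for clopen $\varphi$, $L_\varphi(\alpha,\beta)$ holds if and only if $(z_\alpha,z'_\beta)\in\varphi$;
\item[(F2)] $L_\varphi\cap L_{\varphi_n}=\emptyset$;
\item[(F3)] for all $\varphi$ and $\beta$, all but finitely many $\alpha<\beta$ satisfy $L_\varphi(\alpha,\beta)$ or $L_{\varphi_n}(\alpha,\beta)$ for some $n$;
\item[(F4)] if $\alpha>0$ is a limit ordinal and $L_\varphi(\alpha,\beta)$, then there are $\gamma<\alpha$ and $n$ such that $\alpha\in W_{\gamma,n}$ and $L_\varphi(\alpha',\beta)$ for all $\alpha'\in W_{\gamma,n}\cap\alpha$;
\item[(F5)] $L_\psi(\alpha,\alpha)$ for all $\alpha$.
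\end{itemize}
A \emph{box} is a pair $(A,B)$ of subsets of $\omega_1$ with $A$ stationary and $B$ uncountable. Boxes are ordered by inclusion in both coordinates. A box is \emph{inside} $\varphi$ if $L_\varphi(\alpha,\beta)$ for all $\alpha\in A$ and $\beta\in B$ with $\alpha<\beta$.
\end{definition}

\begin{lemma}
\label{boxes}
Consider a frozen sequence and a box $(A,B)$.
\begin{itemize}
\item[(a)] If for stationarily many $\alpha\in A$ there is $\beta\in B$ with $L_\varphi(\alpha,\beta)$, then some subbox of $(A,B)$ is inside $\varphi$.
\item[(b)] Let $\cM\subseteq\cL$. If for each $\beta\in B$ all but finitely many $\alpha\in A\cap\beta$ satisfy $L_\varphi(\alpha,\beta)$ for some $\varphi\in\cM$, then $\cM$ is \emph{dense below} $(A,B)$, i.e., each subbox of $(A,B)$ has a subbox inside a member of $\cM$.
\item[(c)] Let $Z\subseteq\X$ be a Borel set containing all $z_\alpha$ and $z'_\alpha$, and let $\cM_k\subseteq\cL$, for $k\in\omega$, be dense below $(A,B)$. Then $Z^2\cap\bigcap_k\bigcup_{\varphi\in\cM_k}\|\varphi\|\neq\emptyset$.
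\end{itemize}
In particular, some box is inside $\psi$, and $Z^2\cap\|\psi\|\neq\emptyset$ for every $Z$ as in (c).
\end{lemma}

\begin{proof}
(a): Choose a witness $\beta(\alpha)\geq\alpha$ for each such $\alpha$. By pressing down, one set $W_{\gamma,n}$ witnesses (F4) for $(\alpha,\beta(\alpha))$ for all $\alpha$ in a stationary set $A'$. Intersecting with a club, we may assume that $\beta(\alpha)<\alpha'$ whenever $\alpha<\alpha'$ are in $A'$. Then $(A',\{\beta(\alpha):\alpha\in A'\})$ is inside $\varphi$.

(b): The assumption passes to each subbox $(A',B')$. It implies that for all but finitely many $\alpha\in A'$ there are $\beta\in B'$ and $\varphi\in\cM$ with $L_\varphi(\alpha,\beta)$. As $\cM$ is countable, (a) applies.

(c): Take a continuous surjection of $\omega^\omega$ onto $Z$ and pick a preimage of each $z_\alpha$ and each $z'_\alpha$. Build a decreasing sequence of subboxes $(A_k,B_k)$ of $(A,B)$ such that:
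\begin{itemize}
\item $(A_k,B_k)$ is inside a member of $\cM_k$;
\item if $\varphi$ is the $k$th element of $\cL$, then $(A_k,B_k)$ is inside $\varphi$ or inside some $\varphi_n$ (use (b) and (F3));
\item the preimages of $z_\alpha$, $\alpha\in A_k$, share their first $k$ terms, and so do the preimages of $z'_\beta$, $\beta\in B_k$.
\end{itemize}
Pick $\alpha_k\in A_k$ and $\beta_k\in B_k$ with $\alpha_k<\beta_k$. By (F1) and (F2), Lemma \ref{truth} applies to $\xi_k=(z_{\alpha_k},z'_{\beta_k})$ and the set of all $\varphi$ such that some $(A_k,B_k)$ is inside $\varphi$. The limit is as required; it lies in $Z^2$ because the preimages converge.

The last assertion follows from (F5), (a) and (c).
\end{proof}

\section{The dichotomy}

In this and the next section we fix a nonempty family $\cR$ of infinite subsets of $\omega$ which is closed under finite changes and in which every $\subseteq^*$-decreasing sequence has a $\subseteq^*$-lower bound. Let $P$ be the set of partial functions $p$ from $\omega$ to $2$ with $\omega\setminus\dom p\in\cR$. Functions are sets of pairs, so $p\subseteq^* q$ means that $p\setminus q$ is finite. Two functions are \emph{compatible} if their union is a function. We write $[p]=\{G\in2^\omega:\ p\subseteq G\}$.

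For each $p\in P$ and $i<2$ fix also a set $d_i(p)\supseteq\dom p$ with $\omega\setminus d_i(p)\in\cR$. Let $P_i(p)$ be the compact space of all extensions of $p$ with domain $d_i(p)$. Sections of a set $\cZ\subseteq P\times\X$ are denoted by $\cZ_p$.

\begin{definition}
A set $\cZ\subseteq P\times\X$ is \emph{rich} if for every $p\in P$ there are continuous maps $u^0_p,u^1_p:2^\omega\to\cP(\omega)$ with $u^1_p(w)=\omega\setminus u^0_p(w)$ such that, for $i<2$, the set:
$$\left\{(q,w)\in P_i(p)\times2^\omega:\ \exists_{v}\ (u^i_p(w),v)\in\cZ_q\right\}$$
is everywhere nonmeager. The formula $\psi$ \emph{detects} a set $D\subseteq\X^2$ if, whenever $(\zeta^0,\zeta^1)\in D$ and $z^0,z^1\in\X$ have complementary first coordinates, we have $(z^i,\zeta^\varepsilon)\in\|\psi\|$ for some $i,\varepsilon<2$.
\end{definition}

No definability of $\cZ$ is assumed in the following statement.

\begin{proposition}[PFA]
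\label{dichotomy}
Suppose that $\cZ$ is rich and $\psi$ detects a Borel set $D$. Then at least one of the following holds.
\begin{itemize}
\item[(A)] There are $G\in2^\omega$ and a frozen sequence with all $z_\alpha$ and $z'_\alpha$ in $\bigcup_{p\subseteq G}\cZ_p$.
\item[(B)] There are $p\in P$ and a Borel set $\Sigma\subseteq P_0(p)\times\X$ such that for comeagerly many $q\in P_0(p)$ we have $\cZ_q\subseteq\Sigma_q$ and $(\Sigma_q)^2\cap D=\emptyset$.
\end{itemize}
\end{proposition}

Fix such $\cZ$ and $D$. The rest of this section prepares the proof and takes place in ZFC.

Let $\B$ be the set of pairs $b=(p_b,\Omega_b)$ such that:
\begin{itemize}
\item $p_b\in P$, and $\Omega_b\subseteq\{G\in2^\omega:\ p_b\subseteq^*G\}$ is closed under finite changes;
\item $\Omega_b\cap[p_b]$ is a dense $G_\delta$ subset of $[p_b]$.
\end{itemize}
Put $c\leq b$ if $p_c\supseteq p_b$ and $\Omega_c\subseteq\Omega_b$. Put $b\lhd c$ if $\Omega_c\subseteq\Omega_b$ and $p_b$, $p_c$ are compatible. We will use three simple observations.
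\begin{itemize}
\item[(B1)] If $\Omega_c\subseteq\Omega_b$, then $p_b\subseteq^*p_c$, since a generic element of $[p_c]$ almost extends $p_b$.
\item[(B2)] If $p\in P$ and $p\sd p_b$ is finite, then $(p,\Omega_b)\in\B$. Hence, if $b\lhd c$, then $(p_b\cup p_c,\Omega_c)$ extends both $b$ and $c$.
\item[(B3)] Given countably many closed nowhere dense subsets of $[p_b]$, remove from $\Omega_b$ all finite modifications of their elements. The remaining set $\Omega$ satisfies $(p_b,\Omega)\in\B$.
\end{itemize}
We say that $b$ \emph{lies on} $(G,\Omega)$ if $p_b\subseteq G$ and $\Omega\subseteq\Omega_b$.

Fix $\lambda<\omega_1$ greater than the heights of all members of $\cL$ and put $\Lambda=\lambda+\omega$. For $j\leq\Lambda+3$ choose $H_j=H(\theta_j)$, with $\theta_j$ regular and uncountable, so that $\cP(\B),\cL,\cZ\in H_0$ and $\cP(H_i)\in H_j$ for $i<j$. A \emph{model of level $j$} is a countable $M\prec H_j$ which has as elements $\B$, $\cL$, $\cZ$ and the sequences $(H_k)_{k\leq i}$ for all $i<j$.

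\begin{definition}
A \emph{point} is a pair $y=(b_y,z_y)\in\B\times\X$. A \emph{node of level $j$} is a triple $t=(M_t,b_t,z_t)$, where $M_t$ is a model of level $j$, $(b_t,z_t)$ is a point and:
\begin{itemize}
\item[(G)] for each dense $\cD\subseteq\B$ in $M_t$ and each $G\in\Omega_t$, some element of $\cD\cap M_t$ lies on $(G,\Omega_t)$.
\end{itemize}
Here and below $b_t=(p_t,\Omega_t)$ and $b_y=(p_y,\Omega_y)$, and $t\lhd y$ means $b_t\lhd b_y$. A node or a point $t$ is \emph{true} if $(p_t,z_t)\in\cZ$.
\end{definition}

Let $N_j\subseteq H_j$ be the set of nodes of level $j$. If $t\in N_j$ and $i\leq j$, then $t\res i=(M_t\cap H_i,b_t,z_t)\in N_i$. Conversely, replacing $M_t$ by a model of a higher level whose trace on $H_j$ is $M_t$ gives a node, since (G) depends only on $M_t\cap H_0$.

\begin{lemma}
\label{nodes}
For every model $M$ and every $b\in\B\cap M$ there is a node $t$ with $M_t=M$ and $b_t\leq b$.
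\end{lemma}

\begin{proof}
Take $b=b_0\geq b_1\geq\ldots$ in $\B\cap M$ meeting all dense sets from $M$. By (B2), $G_0=\bigcup_kp_{b_k}$ is total. Moreover, $G_0\in\Omega_{b_k}$ for each $k$. Indeed, $\Omega_{b_k}\cap[p_{b_k}]$ is an intersection of relatively open sets $O\in M$, and by (B2) the conditions $c$ with $[p_c]\subseteq O$ are dense below $b_k$.

Choose $r\in\cR$ disjoint from $\dom p_b$ and almost disjoint from each $\dom p_{b_k}$, and put $p=G_0\res(\omega\setminus r)$. Let $\Omega$ consist of all $G\in\bigcap_k\Omega_{b_k}$ such that $p\subseteq^*G$ and for each dense $\cD\in M$ there are $c\in\cD\cap M$ and $k$ with $c$ lying on $(G,\Omega_{b_k})$. Flipping finitely many coordinates is an automorphism of $\B$ which belongs to $M$, so $\Omega$ is closed under finite changes. All $p_{b_k}$ and all relevant $p_c$ are almost included in $p$, so $\Omega\cap[p]$ is $G_\delta$. It is dense in $[p]$, as it contains $G_0$. Thus $b_t=(p,\Omega)$ works, with any $z_t$.
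\end{proof}

\begin{lemma}
\label{reflect}
Let $t$ be a node.
\begin{itemize}
\item[(a)] Let $G\in\Omega_t$, $E\subseteq\B$ and $E\in M_t$. Suppose that for each $n$ there is $c\in E$ such that $\Omega_c\subseteq\Omega_t$ and $p_c$ is compatible with $G\res(n\cup\dom p_t)$. Then some element of $E\cap M_t$ lies on $(G,\Omega_t)$.
\item[(b)] If $b\in\B$, $c\in\B\cap M_t$ and $\Omega_b\subseteq\Omega_t\cap\Omega_c$, then $\Omega_t\subseteq\Omega_c$.
\end{itemize}
\end{lemma}

\begin{proof}
(a): By (G) there is $c'\in M_t$ lying on $(G,\Omega_t)$ which either extends an element of $E$ or is incompatible with all of them. By (B1), $\dom p_{c'}\subseteq n\cup\dom p_t$ for some $n$. The corresponding $c\in E$ satisfies $c'\lhd c$, so it is compatible with $c'$. Hence $c'$ extends an element of $E$, which can be found in $M_t$.

(b): Apply (a) to $E=\{c':\ \Omega_{c'}\subseteq\Omega_c\}$ and any $G\in\Omega_b\cap[p_b]$.
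\end{proof}

If $t$ has level $>i$, an \emph{$i$-neighborhood} of $t$ is a set $W\subseteq N_i$ with $W\in M_t$ and $t\res i\in W$. The $i$-neighborhoods of $t$ are closed under finite intersections. The next definition assigns truth values to formulas by looking at the nodes of $M_t$ which are near $t$. These values may differ from the actual ones at $(z_t,z_y)$.

\begin{definition}
Let $y$ be a point, $\varphi\in\cL$ and $t$ a node of level $\geq\hgt(\varphi)$. We define $t\Vdash_y\varphi$ recursively.
\begin{itemize}
\item If $\varphi$ is clopen, it means that $(z_t,z_y)\in\varphi$.
\item If $\hgt(\varphi)=i+1$, it means that $t$ has an $i$-neighborhood $W$ such that no $s\in W\cap M_t$ with $s\lhd y$ satisfies $s\Vdash_y\varphi_n$ for any $n$.
\end{itemize}
We say that $t$ \emph{decides} $(y,\varphi)$ if $t\Vdash_y\varphi$ or $t\Vdash_y\varphi_n$ for some $n$.
\end{definition}

Note that $t\Vdash_y\varphi$ depends only on $t\res\hgt(\varphi)$, and that $s\in M_t$ implies $M_s\subseteq M_t$.

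\begin{lemma}
\label{forcing}
Let $i\geq\lambda$, $\varphi\in\cL$, and let $t$ be a node of level $>i$ with $t\lhd y$.
\begin{itemize}
\item[(a)] Each $i$-neighborhood of $t$ contains some $s\in M_t$ with $s\lhd y$.
\item[(b)] If $t\Vdash_y\varphi$, then $t$ has an $i$-neighborhood $V$ such that $s\Vdash_y\varphi$ for all $s\in V\cap M_t$.
\item[(c)] We cannot have both $t\Vdash_y\varphi$ and $t\Vdash_y\varphi_n$.
\item[(d)] Each $i$-neighborhood of $t$ contains some $s\in M_t$ with $s\lhd y$ which decides $(y,\varphi)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a): Given a neighborhood $W$, apply Lemma \ref{reflect}(a) to $\{b_s:\ s\in W\}$ and any $G\in\Omega_y\cap[p_t\cup p_y]$.

The other items are now clear for clopen $\varphi$, so let $\hgt(\varphi)=k+1$.

(b): If $W$ witnesses $t\Vdash_y\varphi$, take $V=\{s\in N_i:\ W\in M_s,\ s\res k\in W\}$.

(c): Let $W$ witness $t\Vdash_y\varphi$ and let $V$ be given by (b) for $\varphi_n$. By (a) there is $s\in V\cap M_t$ with $s\res k\in W$ and $s\lhd y$. Then $s\res k$ contradicts the choice of $W$.

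(d): Given a neighborhood $W$, put $W'=\{s\res k:\ s\in W\}\in M_t\cap H_i$. By (a) there is $s\in W\cap M_t$ with $W'\in M_s$ and $s\lhd y$. If $s\Vdash_y\varphi$, we are done. Otherwise, since $W'$ is a $k$-neighborhood of $s$, there is $s'\in W'\cap M_s$ with $s'\lhd y$ and $s'\Vdash_y\varphi_n$ for some $n$. By elementarity, $s'=s''\res k$ for some $s''\in W\cap M_t$, and $s''$ is as required.
\end{proof}

Finally, let $t$ be a node of level $j$. Call a set \emph{$t$-coded} if it equals $f(t\res i)$ for some $i<j$ and some function $f\in M_t$. There are countably many such sets. Let $C(t)\subseteq\Omega_t$ be obtained as in (B3) from the $t$-coded closed nowhere dense subsets of $[p_t]$. Then $(p_t,C(t))\in\B$ and $C(t)\subseteq C(t\res i)$ for $i\leq j$.

\section{The proof of the dichotomy}

An \emph{atom} is a pair $(t,y)$, where $t$ is a true node of level $\Lambda$, $y$ is a true point, and:
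$$t\lhd y,\qquad\Omega_y\subseteq C(t),\qquad t\Vdash_y\psi.$$
Proposition \ref{dichotomy} follows from the two lemmas below, which concern this statement:
\begin{itemize}
\item[$(*)$] for club many models $M$ of level $\Lambda$ and every $b\in\B\cap M$ there is an atom $(t,y)$ with $M_t=M$ and $b_t\leq b$.
\end{itemize}

\begin{lemma}[PFA]
If $(*)$ holds, then so does (A).
\end{lemma}

\begin{proof}
For an atom $a=(t_a,y_a)$ write $M_a=M_{t_a}$. For $\varphi\in\cL$ and a countable set $X\in M_a$ of nodes of levels $\geq\lambda$, put:
$$O_a(X,\varphi)=\bigcup\left\{[p_s]\cap[p_{y_a}]:\ s\in X,\ s\lhd y_a,\ s\text{ decides }(y_a,\varphi)\right\}.$$
By (B1) these sets are open in $[p_{y_a}]$. Let $\Xi_a\subseteq\Omega_{y_a}$ be obtained as in (B3) from their boundaries. Write $a<a'$ if $a\in M_{a'}$ and $\Omega_{t_{a'}}\subseteq\Xi_a$.

The poset $\bP$ consists of nonempty finite functions $\mathbf{p}$ such that:
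\begin{itemize}
\item $\dom\mathbf{p}$ is a $<$-chain of atoms, and all functions $p_{t_a}$, $p_{y_a}$, for $a\in\dom\mathbf{p}$, are pairwise compatible;
\item each $\mathbf{p}(a)$ is a finite subset of $H_\Lambda$, and $\mathbf{p}(a)\subseteq M_{a'}$ whenever $a<a'$ are in $\dom\mathbf{p}$.
\end{itemize}
The pairs $(y_a,\varphi)$ with $\varphi\in\mathbf{p}(a)\cap\cL$ are the \emph{promises} of $a$ in $\mathbf{p}$. Put $\mathbf{q}\leq\mathbf{p}$ if $\dom\mathbf{p}\subseteq\dom\mathbf{q}$ and for each $a\in\dom\mathbf{p}$:
\begin{itemize}
\item $\mathbf{p}(a)\subseteq\mathbf{q}(a)$;
\item if $a'\in\dom\mathbf{q}\setminus\dom\mathbf{p}$ and $a'<a$, then $t_{a'}$ decides all promises of $a$ in $\mathbf{p}$.
\end{itemize}
Let $b(\mathbf{p})\in\B$ consist of the union of all $p_{t_a}$ and $p_{y_a}$, for $a\in\dom\mathbf{p}$, and of the set $\Xi_a$ for the largest $a\in\dom\mathbf{p}$.

We show that $\bP$ is proper. Let $M^+$ be a countable elementary submodel of a large $H(\chi)$ containing all objects defined so far, let $M=M^+\cap H_\Lambda$ and $\mathbf{p}\in\bP\cap M^+$. By $(*)$ there is an atom $a_1$ with $M_{a_1}=M$ and $b_{t_{a_1}}\leq b(\mathbf{p})$. Then $\mathbf{p}\cup\{(a_1,\emptyset)\}$ extends $\mathbf{p}$, and we will see that it is $M^+$-generic.

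Let $\cD\in M^+$ be dense in $\bP$ and let $\mathbf{q}\in\cD$ extend this condition. Let $a_1<\ldots<a_k$ be the atoms of $\mathbf{q}$ from $a_1$ on, and let $\mathbf{q}^-\in M$ be the restriction of $\mathbf{q}$ to the earlier atoms. List the promises of $a_1,\ldots,a_k$ in $\mathbf{q}$ and let $m$ be their number. Call a node \emph{good} if it decides all of them. Put $j=\lambda+m+1$ and $\Omega=\Omega_{t_{a_1}}$, and fix $G\in\Xi_{a_k}\cap[p_{b(\mathbf{q})}]$.

We define $\cW_l\subseteq(N_j)^l\times\B$, for $l\leq k$, by downward recursion. Let $(s_1,\ldots,s_k,b)\in\cW_k$ if there is $\mathbf{r}\in\cD$ such that $b\leq b(\mathbf{r})$, and $\mathbf{r}$ consists of $\mathbf{q}^-$ and $k$ further atoms above it whose nodes restrict to $s_1,\ldots,s_k$. Given $\cW_l$, for $\vec s\in(N_j)^{l-1}$ and $x\in H_j$ put:
$$E(\vec s,x)=\left\{c\in\B:\ \exists_s\ \big((\vec s,s,c)\in\cW_l,\ x\in M_s\text{ and }c\leq(p_s,C(s))\big)\right\}.$$
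Let $(\vec s,b)\in\cW_{l-1}$ if $E(\vec s,x)$ is dense below $b$ for every $x\in H_j$. Each $\cW_l$ belongs to $M$ and is closed under extending the last coordinate.

\begin{claim}
\label{c1}
Some $b\in\cW_0\cap M$ lies on $(G,\Omega)$.
\end{claim}

\begin{proof}
Put $t_l=t_{a_l}\res j$ and $b^n=(p_{b(\mathbf{q})}\cup G\res n,\Xi_{a_k})$. We show by downward induction that $(t_1,\ldots,t_l,b^n)\in\cW_l$ for all large $n$. For $l=k$ this is witnessed by $\mathbf{q}$. Assume it for some $l\geq1$ and let $\vec s=(t_1,\ldots,t_{l-1})\in M_{a_l}$. By (G) there is $b\in M_{a_l}$ lying on $(G,\Omega_{t_l})$ such that either $(\vec s,b)\in\cW_{l-1}$, or for some $x\in H_j$ no extension of $b$ is in $E(\vec s,x)$. We have $b^n\leq b$ for large $n$. In the second case $x$ could be chosen in $M_{a_l}$, and $t_l$ would witness $b^n\in E(\vec s,x)$ for large $n$, a contradiction. So the first case holds, which completes the step. For $l=1$ this $b$ proves the claim.
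\end{proof}

\begin{claim}
\label{c2}
If $(\vec s,b)\in\cW_{l-1}\cap M$ and $b$ lies on $(G,\Omega)$, then there is $(\vec s,s,c)\in\cW_l\cap M$ such that $s$ is good and $c$ lies on $(G,\Omega)$.
\end{claim}

\begin{proof}
Put:
$$\cV=\{(s\res\lambda,c):\ (\vec s,s,c)\in\cW_l,\ c\leq b_s\}\in M\cap H_{\lambda+1}.$$
For $s\in N_\lambda$ let $K(s)\subseteq[p_s]$ be the closure of $\bigcup\{[p_c]:\ (s,c)\in\cV\}$.

The set $E(\vec s,\cV)$ has an element below $(p_b\cup p_{t_{a_1}}\cup G\res n,\Omega)$ for every $n$. By Lemma \ref{reflect}(a), it has an element in $M$ lying on $(G,\Omega)$. Let $s^0\in M$ witness that this element is in $E(\vec s,\cV)$. Then $b_{s^0}$ lies on $(G,\Omega)$, $\cV\in M_{s^0}$ and $G\in K(s^0\res\lambda)\cap C(s^0)$. The boundary of $K(s^0\res\lambda)$ in $[p_{s^0}]$ is $s^0$-coded, so it does not contain $G$. Hence, for some $n_0$, the node $s^0\res\lambda$ belongs to:
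$$U=\{s\in N_\lambda:\ [p_s]\cap[G\res n_0]\subseteq K(s)\}.$$
Note that $U$ is in every model of level $>\lambda$ containing $\cV$.

For $e\leq m$ we will find $s^e\in N_{j-e}\cap M$ such that $b_{s^e}$ lies on $(G,\Omega)$ and:
\begin{itemize}
\item[$(\dagger_e)$] $\cV\in M_{s^e}$, $s^e\res\lambda\in U$ and $s^e$ decides the first $e$ promises.
\end{itemize}
Suppose that $s^e$ is given, $e<m$, and the next promise is $(y_a,\varphi)$. We have $s^e\lhd y_{a_i}$ for all $i$. By Lemma \ref{forcing}(b), $s^e$ has a $(j-e-1)$-neighborhood $W$ such that all members of $X=W\cap M_{s^e}$ satisfy $(\dagger_e)$. For each $n$, the nodes $s\in W$ with $p_s$ compatible with $G\res n$ form a neighborhood of $s^e$. Applying Lemma \ref{forcing}(d) to these neighborhoods, we see that $G$ is in the closure of $O_a(X,\varphi)$. As $X\in M\subseteq M_a$ and $G\in\Xi_a$, we get $G\in O_a(X,\varphi)$. So some $s^{e+1}\in X$ decides $(y_a,\varphi)$ and satisfies $p_{s^{e+1}}\subseteq G$ and $s^{e+1}\lhd y_a$. Lemma \ref{reflect}(b), applied to $t_{a_1}$, gives $\Omega\subseteq\Omega_{s^{e+1}}$. This finishes the recursion.

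The node $s^m$ is good and has level $\lambda+1$. Take its $\lambda$-neighborhood $V$ such that all members of $V\cap M_{s^m}$ are good. Since $s^m\res\lambda\in U$, we have $G\in K(s^m\res\lambda)$. Therefore Lemma \ref{reflect}(a) applies to $s^m$, $G$ and $\{c:\ \exists_{s'\in V}\ (s',c)\in\cV\}$. We obtain $(s',c)\in\cV\cap M_{s^m}$ with $s'\in V$ and $c$ lying on $(G,\Omega_{s^m})$, hence on $(G,\Omega)$. By elementarity there is $s\in M$ with $s\res\lambda=s'$ and $(\vec s,s,c)\in\cW_l$. This $s$ is good.
\end{proof}

By Claims \ref{c1} and \ref{c2} there is $(s_1,\ldots,s_k,c)\in\cW_k\cap M$ with all $s_l$ good and $c$ lying on $(G,\Omega)$. Take a witness $\mathbf{r}\in\cD\cap M^+$. Then $\mathbf{r}\in M$ and $b(\mathbf{r})$ lies on $(G,\Omega)$, so $\mathbf{r}\cup\mathbf{q}\in\bP$. This condition extends $\mathbf{r}$, as it only adds atoms on top, and it extends $\mathbf{q}$, as the new nodes are good. Thus $\bP$ is proper.

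By $(*)$, the atoms of a generic filter form a chain $(t_\alpha,y_\alpha)_{\alpha<\omega_1}$. For limit $\alpha>0$ we have $M_{t_\alpha}=\bigcup_{\gamma<\alpha}M_{t_\gamma}$. Indeed, if $a<a'$ are consecutive in $\mathbf{p}$ and $x\in M_{a'}$, then we can add $x$ to $\mathbf{p}(a)$, which forces $x$ into the models of all atoms above $a$.

Put $z_\alpha=z_{t_\alpha}$ and $z'_\alpha=z_{y_\alpha}$. For $\alpha\leq\beta$ we have $t_\alpha\lhd y_\beta$, and we let $L_\varphi(\alpha,\beta)$ mean $t_\alpha\Vdash_{y_\beta}\varphi$. Let $(W_{\gamma,n})_n$ list the sets $\{\alpha:\ t_\alpha\res\lambda\in V\}$ for $V\in M_{t_\gamma}$. Then (F1) and (F5) are immediate, (F2) is Lemma \ref{forcing}(c), and (F3) holds because every promise is made by some condition in the filter. Item (F4) follows from Lemma \ref{forcing}(b) and the continuity of the chain.

Add to this structure functions giving the finite exceptional sets in (F3) and the pairs $(\gamma,n)$ in (F4). Then the whole structure, including $p_{t_\alpha}$ and $p_{y_\alpha}$, is given by $\aleph_1$ values from the ground model. Each instance of (F1)--(F5), of membership in $\cZ$ and of compatibility involves finitely many of these values. By PFA some filter decides all of them, and this yields (A).
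\end{proof}

\begin{lemma}
If $(*)$ fails, then (B) holds.
\end{lemma}

\begin{proof}
Suppose that both $(*)$ and (B) fail. By pressing down, there are $b_0\in\B$ and a stationary set $S$ of models of level $\Lambda$ containing $b_0$ such that no atom $(t,y)$ has $M_t\in S$ and $b_t\leq b_0$. Let $S^*$ be the set of true nodes $s\in N_\Lambda$ with $M_s\in S$ and $b_s\leq b_0$. For a countable set $X$, call a point $y$ \emph{$X$-safe} if there is no $s\in S^*\cap X$ with $s\lhd y$, $\Omega_y\subseteq C(s)$ and $s\Vdash_y\psi$. True points are $X$-safe for every $X$.

For $b\in\B$ and $q\in P_i(p_b)$ put $b^q=(q,\{G\in\Omega_b:\ q\subseteq^*G\})$. By the Kuratowski--Ulam theorem, $b^q\in\B$ for comeagerly many $q$. A \emph{twin} is a pair $y=(y^0,y^1)$ of points with the same first coordinate $b_y=(p_y,\Omega_y)$ and with $(z_{y^0},z_{y^1})\in D$. It is $X$-safe if both points are.

\begin{claim}
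\label{c3}
For each $t\in N_{\Lambda+1}$ there is an $M_t$-safe twin $y$ with $b_y\leq b_t$.
\end{claim}

\begin{proof}
Consider the points $y=(b_t^q,z)$, where $q\in P_0(p_t)$ and $b^q_t\in\B$. For nodes $s\in M_t$ of level $\leq\Lambda$, Lemma \ref{reflect}(b) shows that the inclusions $\Omega_y\subseteq\Omega_s$ and $\Omega_y\subseteq C(s)$ are equivalent to $\Omega_t\subseteq\Omega_s$ and $\Omega_t\subseteq C(s)$, respectively. So they do not depend on $y$. Compatibility of $p_s$ with $q$ is a closed condition, and all quantifiers in the definitions of $s\Vdash_y\varphi$ and of $M_t$-safety range over countable sets independent of $y$. Hence there is a Borel $\Sigma\subseteq P_0(p_t)\times\X$ such that such a point is $M_t$-safe if and only if $(q,z)\in\Sigma$. Whenever $b^q_t\in\B$, we have $\cZ_q\subseteq\Sigma_q$. Since (B) fails, $(\Sigma_q)^2$ meets $D$ for one of these $q$.
\end{proof}

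Call $x=(q,w)\in P_i(p_b)\times2^\omega$ \emph{admissible} (for $b$ and $i$) if $b^q\in\B$ and $\cZ_q$ contains some $z$ with first coordinate $u^i_{p_b}(w)$. Fix such a $z$ as a function of $(b,i,x)$. By richness, admissible pairs form an everywhere nonmeager set. For a node $s$ and $x$ admissible for $b_s$ and $i$, put $s[i,x]=(M_s,b_s^q,z)$. This is a true node of the same level as $s$, and the operation commutes with restrictions. Call $x$ \emph{generic over $s$} if it is in no $s$-coded meager subset of $P_i(p_s)\times2^\omega$. For $\sigma,\tau\in2^{<\omega}$ let:
$$P_i(p;\sigma,\tau)=\{(q,w)\in P_i(p)\times2^\omega:\ q\text{ is compatible with }\sigma,\ \tau\subseteq w\}.$$

Consider tuples $(\sigma,\tau,W_0,W_1,\cY)$, where $\sigma,\tau\in2^{<\omega}$, $W_0,W_1\subseteq S^*$, and $\cY$ is a set of pairs $(X,y)$ with $X\subseteq H_\Lambda$ countable and $y$ an $X$-safe twin. Relative to such a tuple we say that:
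\begin{itemize}
\item a node $s$ of level $\geq\Lambda$ is \emph{full} if $p_s$ is compatible with $\sigma$ and, for both $i<2$, the set of admissible $x$ with $(s\res\Lambda)[i,x]\in W_i$ is everywhere nonmeager in $P_i(p_s;\sigma,\tau)$;
\item a node $s\in N_\Lambda$ is \emph{supporting} if it is full and there is $(X,y)\in\cY$ such that $M_s\subseteq X$, $s\lhd y$ and $p_y$ is compatible with $\sigma$.
\end{itemize}
The tuple is a \emph{position} if the models of supporting nodes form a stationary set. By Lemma \ref{nodes} and Claim \ref{c3}, there is a position with $\sigma=\tau=\emptyset$ and $W_0=W_1=S^*$.

A position $(\sigma',\tau',W'_0,W'_1,\cY')$ \emph{refines} $(\sigma,\tau,W_0,W_1,\cY)$ if $\sigma'\supseteq\sigma$, $\tau'\supseteq\tau$, $W'_i\subseteq W_i$, and for each $(X',y)\in\cY'$ there is $X\supseteq X'$ with $(X,y)\in\cY$. For $i,\varepsilon<2$, a position is \emph{$(i,\varepsilon)$-inside} $\varphi$ if $s\Vdash_{y^\varepsilon}\varphi$ whenever $(X,y)\in\cY$, $s\in W_i\cap X$ and $s\lhd y$. This property passes to refinements.

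For the next two claims fix a position and $i<2$. If $\Lambda\leq j\leq\Lambda+2$ and $\cC$ is a club of models of level $j$, let $T_j(\cC)$ be the set of all $s[i,x]$ such that $s\in N_j$ is full, $M_s\in\cC$, $x\in P_i(p_s;\sigma,\tau)$ is admissible and generic over $s$, and $(s\res\Lambda)[i,x]\in W_i$.

\begin{claim}
\label{c4}
There are $s'\in T_j(\cC)$ and $(X,y)\in\cY$ such that $s'\res\Lambda\in X$, $M_{s'}\cap H_\Lambda\subseteq X$, $s'\lhd y$, $\Omega_y\subseteq C(s')$ and $p_y$ is compatible with $\sigma$.
\end{claim}

\begin{proof}
By stationarity there is $t\in N_{j+1}$ such that $\cC,T_j(\cC)\in M_t$ and $t\res\Lambda$ is supporting, as witnessed by some $(X,y)$. Take $G\in\Omega_y$ extending $\sigma\cup p_t\cup p_y$. Since $t$ is full and $M_t\cap H_j\in\cC$, for each $n$ there is $x=(q,w)$ with $q$ compatible with $G\res n$ and $(t\res j)[i,x]\in T_j(\cC)$. So Lemma \ref{reflect}(a) applies to $\{(p_{s'},C(s')):\ s'\in T_j(\cC)\}$. It gives $s'\in T_j(\cC)\cap M_t$ with $p_{s'}\subseteq G$ and $\Omega_t\subseteq C(s')$, which is as required.
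\end{proof}

\begin{claim}
\label{c5}
For all $\varphi\in\cL$ and $\varepsilon<2$, some refinement of the position is $(i,\varepsilon)$-inside $\varphi$ or $(i,\varepsilon)$-inside some $\varphi_n$.
\end{claim}

\begin{proof}
Let $\cC$ be any club of models of level $\Lambda+1$, all of which contain $W_i$ and the operation $(s,x)\mapsto s[i,x]$ on $N_\Lambda$. Put $T=T_{\Lambda+1}(\cC)$. Apply Claim \ref{c4} with $j=\Lambda+2$ to a club of models $M$ such that $T\in M$ and $M\cap H_{\Lambda+1}\in\cC$. We get $s'$ and $(X,y)$, and $T$ is a $(\Lambda+1)$-neighborhood of $s'$.

By Lemma \ref{forcing}(d) there is $s[i,x]\in T\cap M_{s'}$, with $s$ and $x=(q,w)$ as in the definition of $T$, such that $s[i,x]\lhd y$ and $s[i,x]\Vdash_{y^\varepsilon}\varphi'$, where $\varphi'$ is $\varphi$ or some $\varphi_n$. In particular, $s\lhd y$ and $M_s\cap H_\Lambda\subseteq X$. By Lemma \ref{forcing}(b), $s[i,x]$ has a $\Lambda$-neighborhood $V\in M_s$ such that $s''\Vdash_{y^\varepsilon}\varphi'$ for all $s''\in V\cap M_s$.

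The set $Q$ of admissible $x'$ with $(s\res\Lambda)[i,x']\in W_i\cap V$ contains $x$. The elements of $Q$ having no neighborhood in which $Q$ is everywhere nonmeager form an $s$-coded meager set, so $x$ is not one of them. The functions $q$, $\sigma$ and $p_y$ are pairwise compatible. Hence there are $\sigma'\supseteq\sigma$, compatible with $q\cup p_y$, and $\tau'\supseteq\tau$ such that $Q$ is everywhere nonmeager in $P_i(p_s;\sigma',\tau')$.

As $\cC$ can be taken inside any given club, such data exist for stationarily many models $M_s$. By pressing down, $\varphi'$, $V$, $\sigma'$ and $\tau'$ are the same for stationarily many of them. Let $\cY'$ consist of the corresponding pairs $(M_s\cap H_\Lambda,y)$. Replace $\sigma$, $\tau$, $W_i$, $\cY$ by $\sigma'$, $\tau'$, $W_i\cap V$, $\cY'$ and keep $W_{1-i}$. The corresponding nodes $s\res\Lambda$ are supporting for the new tuple, since $P_{1-i}(p_s;\sigma',\tau')$ is a nonempty open subset of $P_{1-i}(p_s;\sigma,\tau)$. So it is a refinement, and it is $(i,\varepsilon)$-inside $\varphi'$.
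\end{proof}

Take a continuous surjection of $\omega^\omega$ onto $D$ and pick a preimage of $(z_{y^0},z_{y^1})$ for every twin $y$. For each $k$, every position has a refinement in which:
\begin{itemize}
\item[(i)] the preimages of all twins occurring in $\cY$ share their first $k$ terms;
\item[(ii)] for some $e\subseteq k$, the first coordinate of $z_s$ meets $k$ in $e$ for all $s\in W_0$, and in $k\setminus e$ for all $s\in W_1$.
\end{itemize}
Indeed, for each supporting $s$ pick a witness $(X,y)$, and pick $\tau'\supseteq\tau$ and $e$ such that $u^0_{p_s}(w)\cap k=e$ for all $w\supseteq\tau'$. Stationarily many of the models give the same $\tau'$, the same $e$ and the same first $k$ terms of the preimage. Now replace $\tau$ by $\tau'$ and shrink $W_0$, $W_1$ and $\cY$ accordingly.

Build a sequence of positions, each refining the previous one, such that the $k$th satisfies (i) and (ii), and such that the conclusion of Claim \ref{c5} is met for all $i$, $\varepsilon$ and $\varphi$. Let $T^{i,\varepsilon}$ be the set of $\varphi\in\cL$ such that one of these positions is $(i,\varepsilon)$-inside $\varphi$. Applying Claim \ref{c4} with $j=\Lambda$ to the $k$th position, we get $(X,y_{i,k})\in\cY$ and $s_{i,k}\in W_i\cap X$ with $s_{i,k}\lhd y_{i,k}$ and $\Omega_{y_{i,k}}\subseteq C(s_{i,k})$. By Lemma \ref{forcing}(c), $T^{i,\varepsilon}$ never contains both $\varphi$ and $\varphi_n$. By safety, $\psi\notin T^{i,\varepsilon}$.

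By Lemma \ref{truth}, the pairs $(z_{s_{i,k}},z_{y^\varepsilon_{i,k}})$ converge, as $k\to\infty$, to a pair outside $\|\psi\|$. Its first term $z^i$ does not depend on $\varepsilon$. By (i), its second term $\zeta^\varepsilon$ does not depend on $i$, and $(\zeta^0,\zeta^1)\in D$. By (ii), $z^0$ and $z^1$ have complementary first coordinates. This is impossible, as $\psi$ detects $D$.
\end{proof}

\section{The lifting theorem}

Fix a Borel ideal $\I$, a homomorphism $\Phi:\cP(\omega)\to\cP(\omega)/\I$ and any lifting $\Phi_*$ of $\Phi$. We identify $2^\omega$ with $\cP(\omega)$. Put:
$$\K=\{a\subseteq\omega:\ \Phi\text{ has a continuous lifting on }\cP(a)\}.$$
This is an ideal, possibly improper. The first lemma is the standard stabilizer argument (cf. \cite{AQ}, \cite{Biba}).

\begin{lemma}
\label{stab}
Let $\J$ be a nonmeager ideal on an infinite set $a\subseteq\omega$, and let $Q\subseteq\cP(a)$ be comeager. If $\Phi$ has a Baire measurable lifting $f:\cP(a)\to\cP(\omega)$ on $\J\cap Q$, then it has a continuous lifting on $\J$.
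\end{lemma}

\begin{proof}
We may assume that $f$ is continuous on $Q$. There are disjoint finite sets $I_n\subseteq a$ and $s_n\subseteq I_n$ such that $Q$ contains each $x\subseteq a$ with $x\cap I_n=s_n$ for infinitely many $n$. Passing to a subsequence, assume that $\bigcup_ns_n\in\J$. Put $a_0=\bigcup_nI_{2n}$, $a_1=a\setminus a_0$ and $c_i=a_i\cap\bigcup_ns_n$. The required lifting is:
$$x\mapsto\bigcup_{i<2}\Big(f\big((x\cap a_i)\cup c_{1-i}\big)\cap\Phi_*(a_i)\Big).\qedhere$$
\end{proof}

\begin{lemma}[PFA]
\label{local}
Let $J_\sigma\subseteq\omega$, for $\sigma\in2^{<\omega}$, be pairwise disjoint nonempty finite sets. Then $\bigcup_kJ_{x\res k}\in\K$ for some $x\in2^\omega$. In particular, $\K$ is nonmeager.
\end{lemma}

\begin{proof}
For a partial function $e$ from $\omega$ to $2$ let $J(e)$ be the union of all $J_\sigma$ with $\sigma$ compatible with $e$. Say that $r\subseteq\omega$ \emph{covers} $e$ if $J(e')\subseteq^*r$ for every partial function $e'$ with $e'\sd e$ finite. Then $r$ also covers every function almost extending $e$.

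For $s\in2^{<\omega_1}$ we construct $e_s$ with co-infinite domain and $r_s$ covering $e_s$. We require that $r_s$ be the disjoint union of $r_{s^\frown0}$ and $r_{s^\frown1}$, and that $s\subseteq s'$ imply $e_s\subseteq^*e_{s'}$ and $r_{s'}\subseteq^*r_s$. Start with $e_\emptyset=\emptyset$ and $r_\emptyset=\omega$.

Given $s$, split $\omega\setminus\dom e_s$ into two infinite sets, and let $e_{s^\frown i}$ extend $e_s$ by the constant $i$ on the first of them. If $e'$ and $e''$ are finite modifications of $e_{s^\frown0}$ and $e_{s^\frown1}$, then $J(e')\cap J(e'')$ is finite. Two countable orthogonal families can be separated modulo $\Fin$, which gives the partition of $r_s$. At a limit stage let $e_s$ be a function with co-infinite domain almost extending the earlier ones. Let $r_s$ lie, modulo $\Fin$, above the countably many sets $J(e')$ with $e'\sd e_s$ finite, and below all earlier sets $r_{s\res\xi}$.

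Let $\cR$ consist of all finite modifications of the sets $r_s$. It satisfies the assumptions of Section 3, because incomparable $s$ give almost disjoint sets. Each member of $\cR$ almost includes some $\bigcup_kJ_{x\res k}$, so it suffices to show that $\cR\cap\K\neq\emptyset$.

For $p\in P$ split $\omega\setminus\dom p$ into $r_0(p),r_1(p)\in\cR$ and put $d_i(p)=\dom p\cup r_i(p)$. Let:
$$\cZ_p=\left\{(u,v)\in\X:\ \forall_{G\in[p]}\ u\cap(v\sd\Phi_*(G))\in\I\right\}.$$
Let $u^0_p$ be constantly equal to $\Phi_*(d_0(p))$ and $u^1_p$ to its complement. Since $\Phi$ is a homomorphism, $(u^i_p,\Phi_*(q^{-1}(1)))\in\cZ_q$ for all $q\in P_i(p)$. So $\cZ$ is rich. Choose $\psi$, a fragment containing it, and $D$ with:
\begin{align*}
\|\psi\|&=\{((u,v),(u',v')):\ u\cap u'\cap(v\sd v')\notin\I\},\\
D&=\{((u,v),(u,v')):\ u\cap(v\sd v')\notin\I\}.
\end{align*}
Then $\psi$ detects $D$, as $\I$ is an ideal. Apply Proposition \ref{dichotomy}.

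In case (A), the Borel set $Z=\{(u,v):\ u\cap(v\sd\Phi_*(G))\in\I\}$ contains all $z_\alpha$ and $z'_\alpha$, but $Z^2\cap\|\psi\|=\emptyset$. This contradicts Lemma \ref{boxes}.

So (B) holds for some $p$ and $\Sigma$. Identify $q\in P_0(p)$ with $x=q^{-1}(1)\cap r_0(p)$. For comeagerly many $x$ there is $v$ with $(u^0_p,v)\in\Sigma_q$, and each such $v$ agrees with $\Phi_*(q^{-1}(1))$ on $u^0_p$ modulo $\I$, so that $v\cap\Phi_*(r_0(p))\in\Phi(x)$. The Jankov--von Neumann theorem and Lemma \ref{stab} give $r_0(p)\in\K$.

The last assertion follows from the Jalali-Naini--Talagrand theorem.
\end{proof}

It remains to glue the local liftings. Call a continuous $F:\cP(\omega)\to\cP(\omega)$ \emph{almost additive} if $F(x\sd x')\sd F(x)\sd F(x')\in\I$ for comeagerly many $(x,x')$. Such maps form a Borel subset of the Polish space of continuous maps. The next lemma is a routine category argument.

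\begin{lemma}
\label{hat}
If $F$ is almost additive, then for every $x$ the class of $F(x\sd x')\sd F(x')$ modulo $\I$ has one value $\hat F(x)$ for comeagerly many $x'$. The map $\hat F$ preserves $\sd$, and $F(x)\in\hat F(x)$ for comeagerly many $x$. The relations ``$v\in\hat F(x)$'' and ``$\hat F=\hat F'$ on $\cP(c)$'' are Borel in all their variables.
\end{lemma}

\begin{proof}
Fix $x$. For comeagerly many $(x',x'')$, both $F(x\sd x')\sd F(x\sd x'')$ and $F(x')\sd F(x'')$ equal $F(x'\sd x'')$ modulo $\I$. By the Kuratowski--Ulam theorem, $\hat F(x)$ is well defined. Computing $\hat F(x_1)$ at a generic $x'$ and $\hat F(x_2)$ at $x_1\sd x'$ shows that their sum is $\hat F(x_1\sd x_2)$. Two maps preserving $\sd$ agree on $\cP(c)$ as soon as they agree on a comeager subset of $\cP(c)$. The remaining assertions now follow from the Kuratowski--Ulam theorem and the preservation of Borel sets by category quantifiers.
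\end{proof}

\begin{lemma}[PFA]
\label{global}
$\Phi$ has a continuous lifting on $\K$.
\end{lemma}

\begin{proof}
Using a Borel isomorphism in the second coordinate, regard the elements of $\X$ as pairs $(a,F)$ with $F$ continuous. Let $Z$ be the Borel set of those $(a,F)$ for which $F$ is almost additive and $\hat F(e)=\Phi(e)$ for all finite $e\subseteq a$. Put:
$$Z_0=\{(a,F)\in Z:\ a\in\K,\ \hat F=\Phi\text{ on }\cP(a)\}.$$
Each $a\in\K$ occurs in $Z_0$: compose a continuous lifting on $\cP(a)$ with $x\mapsto x\cap a$. For $\xi=((a,F),(a',F'))\in Z^2$ consider the ideal:
$$\Agr(\xi)=\{c\subseteq\omega:\ \hat F=\hat F'\text{ on }\cP(a\cap a'\cap c)\}.$$
Let $\Gamma$ be the Borel set of $\xi\in Z^2$ for which this ideal is proper. Let $\|\psi\|=\Gamma\cup(\X^2\setminus Z^2)$ and let $D$ consist of the elements of $\Gamma$ with $a=a'$. Then $\psi$ detects $D$, since maps which preserve $\sd$ and agree on $\cP(a\cap u)$ and on $\cP(a\setminus u)$ agree on $\cP(a)$.

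Let $\cR$ be the family of cofinite sets, $d_i(p)=\dom p$, $u^0_p(w)=w$ and $\cZ=P\times Z_0$. By Lemma \ref{local}, $\K$ is nonmeager. It is closed under finite changes, so $\K$ and $\{\omega\setminus a:\ a\in\K\}$ are everywhere nonmeager. Hence $\cZ$ is rich.

To each $\xi\in\Gamma$ assign a partition $\Pi(\xi)$ of $\omega$ into consecutive finite intervals such that no member of $\Agr(\xi)$ includes infinitely many of them. The assignment can be made Borel. Indeed, the inductive proof that Borel sets have the Baire property, carried out with the parameter $\xi$, gives dense open sets, coded by Borel functions of $\xi$, whose intersection misses $\Agr(\xi)$. The usual recursive choice of the intervals from these codes is Borel.

For a finite sequence $\pi$ of intervals let $o_\pi$ be a formula defining the set of $\xi\in\Gamma$ such that $\Pi(\xi)$ begins with $\pi$; we consider only those $\pi$ which begin some partition of $\omega$. For $m\geq1$ let $\kappa_m$ be a sequence listing all $o_\pi$ with $\pi$ of length $m$. Thus $\|\kappa_m\|=\X^2\setminus\Gamma$. Let $\cL$ be a fragment containing $\psi$ and all $\kappa_m$, and apply Proposition \ref{dichotomy}.

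In case (B), since $P_0(p)$ is a singleton, we get a Borel set $\Sigma\supseteq Z_0$ with $\Sigma^2\cap D=\emptyset$. If $a\in\K$ and $(a,F)\in\Sigma\cap Z$, then $\hat F(a)=\Phi(a)$. So a Baire measurable uniformization of the analytic set:
$$\{(a,v):\ \exists_F\ ((a,F)\in\Sigma\cap Z\text{ and }v\in\hat F(a))\}$$
lifts $\Phi$ on $\K$, and Lemma \ref{stab} finishes the proof.

Suppose towards a contradiction that (A) holds, so that there is a frozen sequence in $(Z_0)^2$. Take a box $(A,B)$ inside $\psi$. As $Z^2\cap\|\psi\|\cap\|\kappa_m\|=\emptyset$, no subbox is inside $\kappa_m$, by Lemma \ref{boxes}(c). By Lemma \ref{boxes}(a), after removing a nonstationary set from $A$, no pair from $A\times B$ is in any $L_{\kappa_m}$. Now (F3) gives:
\begin{itemize}
\item[$(\ddagger)$] for all $\beta\in B$ and $m\geq1$, for all but finitely many $\alpha\in A\cap\beta$ there is $\pi$ of length $m$ with $L_{o_\pi}(\alpha,\beta)$.
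\end{itemize}
Given sets $J_\sigma$, say that $k$ \emph{serves} $(\alpha,\beta)$ if there is $\pi$ such that $L_{o_\pi}(\alpha,\beta)$ and each $J_\sigma$ with $|\sigma|=k$ is a term of $\pi$.

\begin{claim}
\label{c6}
There are pairwise disjoint nonempty finite sets $J_\sigma$, for $\sigma\in2^{<\omega}$, and a stationary $A'\subseteq A$ with the following property: for all $\beta\in B$ and $n$, for all but finitely many $\alpha\in A'\cap\beta$, some $k\geq n$ serves $(\alpha,\beta)$.
\end{claim}

\begin{proof}
A condition $\mathbf{p}$ consists of $n_\mathbf{p}\in\omega$, pairwise disjoint nonempty finite sets $J_\sigma$ for $|\sigma|<n_\mathbf{p}$, a finite partial function $h_\mathbf{p}$ from $A$ to $\omega$, and a finite $B_\mathbf{p}\subseteq B$. Put $\mathbf{q}\leq\mathbf{p}$ if $\mathbf{q}$ extends $\mathbf{p}$ in each coordinate, and some $k\in[n_\mathbf{p},n_\mathbf{q})$ serves $(\alpha,\beta)$ whenever $\alpha\in\dom h_\mathbf{q}\setminus\dom h_\mathbf{p}$, $h_\mathbf{q}(\alpha)<n_\mathbf{p}$ and $\alpha<\beta\in B_\mathbf{p}$.

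This poset is ccc. Given uncountably many conditions, we can find among them $\mathbf{p}_i$, for $i\leq\omega$, with the same $n$ and the same sets $J_\sigma$, such that the sets $\dom h_{\mathbf{p}_i}\cup B_{\mathbf{p}_i}$ have equal size and form a $\Delta$-system. We may also assume that the conditions agree on the root, and that the remaining parts (the tails) lie above the root and one above another. Let $\ell\geq1$ bound the square of the size of a tail, let $n_0\supseteq\bigcup_\sigma J_\sigma$ be an integer and $N=2^{n+\ell}$. By $(\ddagger)$ there is $i<\omega$ such that for each pair $(\alpha,\beta)\in A\times B$, with $\alpha$ in the tail of $\mathbf{p}_i$ and $\beta$ in the tail of $\mathbf{p}_\omega$, we can fix $\pi$ of length $n_0+\ell N$ with $L_{o_\pi}(\alpha,\beta)$.

Delete the first $n_0$ terms of each of these at most $\ell$ sequences. Take the sequence whose $N$th term ends first and reserve its first $N$ terms for its pair. Delete the first $N$ terms of all other sequences, and repeat with those. In this way each pair gets $N$ intervals, and all reserved intervals are pairwise disjoint and miss $n_0$. Use them as the sets $J_\sigma$ on new levels, one level for each pair. Together with the unions of the other coordinates, this gives a common extension of $\mathbf{p}_i$ and $\mathbf{p}_\omega$.

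We can always increase $n_\mathbf{p}$, add any $\beta\in B$ to $B_\mathbf{p}$, and add any $\alpha\in A$ to $\dom h_\mathbf{p}$ (with a value $\geq n_\mathbf{p}$). A filter meeting these $\aleph_1$ dense sets gives the sets $J_\sigma$ and a function $h:A\to\omega$. Let $A'$ be a stationary set on which $h$ is constant.
\end{proof}

By Lemma \ref{local}, $c=\bigcup_kJ_{x\res k}\in\K$ for some $x$. The set:
$$Z_c=\{(a,F)\in Z:\ \hat F=\Phi\text{ on }\cP(a\cap c)\}$$
includes $Z_0$, and it is Borel by Lemma \ref{hat}, since $c\in\K$. Let $\cM_n$ consist of all $o_\pi$ such that some $J_{x\res k}$ with $k\geq n$ is a term of $\pi$. By Claim \ref{c6} and Lemma \ref{boxes}(b), each $\cM_n$ is dense below $(A',B)$. Lemma \ref{boxes}(c) gives $\xi\in(Z_c)^2\cap\Gamma$ such that $c$ includes infinitely many intervals of $\Pi(\xi)$. But $\xi\in(Z_c)^2$ implies $c\in\Agr(\xi)$. This contradicts the choice of $\Pi(\xi)$.
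\end{proof}

\begin{theorem}[PFA]
\label{main}
For every Borel ideal $\I$, every homomorphism $\Phi:\cP(\omega)\to\cP(\omega)/\I$ has a continuous lifting on a nonmeager ideal. Moreover, on this ideal $\Phi$ coincides with a homomorphism $\Psi:\cP(\omega)\to\cP(\omega)/\I$ which has a continuous lifting on all of $\cP(\omega)$.
\end{theorem}

\begin{proof}
By Lemmas \ref{local} and \ref{global}, $\K$ is nonmeager and some continuous $F$ lifts $\Phi$ on $\K$. The pairs at which $F$ preserves $\sd$ and $\cap$ modulo $\I$ form a Borel set including $\K\times\K$. This set is comeager by the Kuratowski--Ulam theorem, so $\Psi=\hat F$ is defined. Computing $\hat F(x)$ at a generic $x'\in\K$ shows that $\Psi=\Phi$ on $\K$.

The map $(x,x')\mapsto x\cap x'$ is continuous and open, so $\Psi(x\cap x')=\Psi(x)\cap\Psi(x')$ for comeagerly many pairs. Both sides preserve $\sd$ in each variable, so the equality holds for all pairs. Finally, $\Psi$ has a continuous lifting by Lemma \ref{hat}, the Jankov--von Neumann theorem and Lemma \ref{stab}.
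\end{proof}

A lifting of a map defined on $\cP(\omega)/\J$ means a lifting of its composition with the quotient map.

\begin{corollary}[PFA]
\label{cor}
Let $\I$ be a Borel ideal and $\J$ an analytic ideal.
\begin{itemize}
\item[(a)] If there is an injective homomorphism from $\cP(\omega)/\J$ to $\cP(\omega)/\I$, then there is one with a continuous lifting. In that case $\J$ is a continuous preimage of $\I$, and $\rk(\J)\leq\rk(\I\cap\cP(B))$ for some $B\notin\I$, where $\I\cap\cP(B)$ is regarded as an ideal on $B$.
\item[(b)] Every isomorphism from $\cP(\omega)/\J$ onto $\cP(\omega)/\I$ has a continuous lifting. Hence the algebra $\cP(\omega)/\I$ determines the Borel class and the rank of $\I$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $\Phi:\cP(\omega)\to\cP(\omega)/\I$ be the induced homomorphism with kernel $\J$, and let $\K$ and $\Psi$ be as above. If $\J'$ is an analytic ideal and $a\notin\J'$, then $a$ has a subset in $\K\setminus\J'$, because $\J'\cap\cP(a)$ is meager in $\cP(a)$ and $\K\cap\cP(a)$ is not. So an analytic ideal is determined by its intersection with $\K$, and $\ker\Psi=\J$.

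(a): The map $\Psi$ induces the required homomorphism. If $F$ is its continuous lifting and $B=F(\omega)$, then $\J=F^{-1}[\I]$. Moreover, $x\mapsto F(x)\cap B$ sends $\J$ into $\I\cap\cP(B)$ and the filter dual to $\J$ into the filter on $B$ dual to $\I\cap\cP(B)$. Thus separating sets pull back.

(b): If $\Phi(a)\not\leq\Psi(a)$, then by surjectivity $\Phi(a)\setminus\Psi(a)=\Phi(a')$ for some $a'\subseteq a$ with $a'\notin\J$. Take $x\subseteq a'$ in $\K\setminus\J$. Then $\Phi(x)=\Psi(x)$ is nonzero, lies below $\Psi(a)$ and is disjoint from $\Psi(a)$, which is impossible. So $\Phi(a)\leq\Psi(a)$ for all $a$. Applying this also to $\omega\setminus a$, we get $\Phi=\Psi$. In particular, $\J$ is Borel, and the argument from (a) applies in both directions with $\omega$ in place of $B$.
\end{proof}

For example, under PFA the quotient by $\Fin^{n+1}$ does not embed into the quotient by $\Fin^n$, for any $n\geq1$. Indeed, by results of G. Debs and J. Saint Raymond recalled in \cite[Section 1]{Kwela}, $\Fin^n$ is $\mathbf{\Sigma}^0_{2n}$, while $\Fin^{n+1}$ is not $\mathbf{\Pi}^0_{2n+2}$.

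\end{document}
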